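\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\FEt}{FEt}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\inv}{inv}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
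\newtheorem{question}[equation]{Question}

\title[A $p$-adic analytic Neukirch--Uchida theorem]{Rigidity of Local Galois Groups and a $p$-adic Analytic Neukirch--Uchida Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a normal complete noetherian local domain of mixed characteristic, with finite residue field and of dimension at least $2$, is determined by the absolute Galois group of its fraction field. The same holds for normal affinoid domains of positive dimension over a $p$-adic field. More precisely, every isomorphism between two such Galois groups comes from a unique isomorphism of algebraic closures. We assume no compatibility with a ground field or with ramification filtrations. We also show that the result fails for excellent henselian local rings and for $\Z[[T]]$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

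\subsection{Fields determined by their Galois groups}

In \cite{Ne}, J.~Neukirch discovered that the absolute Galois group of a number field remembers the primes of that field. His work led to the following basic problem of birational anabelian geometry:

\begin{question}\label{q:main}
Let $K$ and $K'$ be fields of ``arithmetic nature''. Is every isomorphism of profinite groups $G_K\to G_{K'}$ induced by an isomorphism of fields?
\end{question}

The answer is positive for global fields by the theorems of Neukirch and Uchida (see \cite[Ch.~XII]{NSW}). Pop extended this to all infinite finitely generated fields, up to inseparable extensions (see \cite{Po94,Po00}). For $p$-adic fields the answer is negative (see \cite{JR}), but Mochizuki showed that it is positive for isomorphisms that respect the ramification filtration (see \cite{Mo97}). He also treated function fields over a $p$-adic field $k$, for isomorphisms over $G_k$ (see \cite{Mo99}).

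In this paper, we answer Question~\ref{q:main} for the function fields of affine $p$-adic formal schemes. Fix a prime $p$. We call a domain \emph{special} if it has characteristic $0$ and is a quotient of some ring $\Z_p\langle S_1,\dots,S_m\rangle[[T_1,\dots,T_n]]$. The normal special domains of dimension $1$ are the rings of integers of $p$-adic fields. These turn out to be the only exceptions:

\begin{thm}[Analytic Neukirch--Uchida; see \S\ref{sec:end}]\label{thm:main}
Let $R$ and $R'$ be normal special domains of Krull dimension at least $2$, with fraction fields $K$ and $K'$. For every isomorphism of profinite groups $\alpha\colon G_K\to G_{K'}$, there is a unique field isomorphism $\theta\colon\ov{K'}\to\ov K$ such that
\[
\alpha(g)=\theta^{-1}g\,\theta\qquad\text{for all }g\in G_K.
\]
Moreover, $\theta(R')=R$. In particular, $\Out(G_K)\simeq\Aut(K)=\Aut(R)$.
\end{thm}

We single out two cases. The first one follows from the Cohen structure theorem.

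\begin{cor}[Complete local rings]
Let $R$ and $R'$ be normal complete noetherian local domains of mixed characteristic $(0,p)$ and dimension at least $2$, with finite residue fields. Then every isomorphism $G_{\Frac R}\to G_{\Frac R'}$ is induced, up to conjugation, by a unique ring isomorphism $R'\to R$.
\end{cor}

\begin{cor}[Affinoid algebras]
Let $A$ and $A'$ be normal affinoid domains of positive dimension over finite extensions of $\Q_p$. Then every isomorphism $G_{\Frac A}\to G_{\Frac A'}$ is induced, up to conjugation, by a unique ring isomorphism $A'\to A$.
\end{cor}

For instance, the outer automorphisms of the absolute Galois group of $\Frac\Z_p[[T]]$ are exactly the substitutions $T\mapsto f(T)$ with $f\in\Z_p[[T]]$, $f(0)\in p\Z_p$ and $f'(0)\in\Z_p^\times$. To our knowledge, Question~\ref{q:main} was open even for this field. Earlier anabelian work on affinoid curves and formal germs of curves includes Sa\"idi's study \cite{Sa} of sections of their fundamental groups.

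The hypotheses of Theorem~\ref{thm:main} cannot be relaxed in the obvious ways. The theorem is false in dimension $1$ by \cite{JR}. Complete local rings cannot be replaced by excellent henselian ones (Proposition~\ref{prop:henselian}). Finally, the absolute Galois group of $\Frac\Z[[T]]$ has automorphisms that are not induced by field automorphisms (Proposition~\ref{prop:ZT}).

\subsection{Rigidity of local Galois groups}

We now describe the proof. By the Galois characterization of $p$-adically closed fields, due to Efrat, Koenigsmann and Pop, the subgroups of $G_K$ that are isomorphic to $p$-adic Galois groups come from points. This is the starting point of Koenigsmann's proof of the birational $p$-adic section conjecture (see \cite{Ko05} and \cite{St}), and we use it in the same way. Thus $\alpha$ yields an isomorphism of $p$-adic Galois groups at each point of a rigid-analytic space attached to $R$.

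The difficulty is that such an isomorphism need not come from a field isomorphism, and it might vary with the point. We first rule out the variation:

\begin{thm}[Rigidity; Theorem~\ref{thm:rigidity}]
Let $D$ be a closed polydisc over a $p$-adic field $E$, let $k'$ be a $p$-adic field, and let $q\colon\pi_1(D)\to G_{k'}$ be a continuous homomorphism. Suppose that $q$ is injective with open image on the decomposition group of every point of $D$. Then $q$ factors through $G_E$.
\end{thm}

Next, we use the fact that the values of a non-constant analytic function contain a ball. This forces the resulting isomorphism of $p$-adic Galois groups to respect the topology of $\ov{\Q}_p$, so it comes from a field isomorphism by a criterion of Mochizuki. The idea of verifying this criterion by geometric means is also his (see \cite[\S3]{Mo12}).

At this stage, each element of $R'$ defines a locally analytic function on the space attached to $R$. We show that this function lies in $R$ by means of the $p$-adic Riemann--Hilbert functor of Liu and Zhu \cite{LZ}.

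\subsection{Conventions}

A \emph{$p$-adic field} is a finite extension of $\Q_p$. Homomorphisms of profinite groups and their cohomology are continuous. Points of rigid-analytic spaces are classical points.

For each algebraically closed field of characteristic $0$ that occurs, we choose a generator of $\Z_p(1)$. So $\Z_p(1)$ is the group $\Z_p$, with Galois action through the cyclotomic character $\chi$. We write $\wh M=\lim_n M/p^n$ for an abelian group $M$. We identify $H^1(G_F,\Z_p(1))$ with $\wh{F^\times}$ and denote the Kummer class of $f$ by $[f]$.

For a $p$-adic field $E$, we define two $\Z_p$-linear maps $v,\tau\colon\wh{E^\times}\to\Q_p$. The map $v$ extends the valuation with $v(p)=1$, so its kernel is $1+\m_E$. The map $\tau$ is $[E:\Q_p]^{-1}\log\circ N_{E/\Q_p}$, where $\log p=0$.

\section{Rigidity of local Galois groups}

\subsection{Isomorphisms of \texorpdfstring{$p$}{p}-adic Galois groups}

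In this subsection, $E$ and $E'$ are $p$-adic fields and $\beta\colon G_E\to G_{E'}$ is an isomorphism. We recall what $\beta$ preserves, and when it comes from a field isomorphism.

\begin{lemma}\label{lem:cft}
We have $\chi\circ\beta=\chi$, so $\beta$ induces an isomorphism $\beta^*\colon\wh{E'^\times}\to\wh{E^\times}$. There is a unit $u\in\Z_p^\times$ such that $v\circ\beta^*=u\cdot v$ and $\tau\circ\beta^*=u\cdot\tau$.
\end{lemma}

\begin{proof}
By \cite[Prop.~1.2.1]{Mo04}, the fields $E$ and $E'$ have the same degree and the same ramification index over $\Q_p$. By the same result, $\beta$ respects inertia, Frobenius and the cyclotomic character.

The invariant map identifies $H^2(-,\Z_p(1))$ with $\Z_p$ for both groups. Hence $\inv\circ\beta^*=u\cdot\inv$ for some $u\in\Z_p^\times$. For a character $\phi\colon G_E\to\Z_p$, local class field theory gives $\inv(\phi\cup[c])=\phi(\mathrm{rec}(c))$, up to a universal sign. We get the first formula by taking for $\phi$ the unramified character that sends Frobenius to $1$. We get the second one by taking $\phi=\log\chi$.
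\end{proof}

\begin{construction}
By Lemma~\ref{lem:cft}, $\beta^*$ maps $1+\m_{E'}$ onto $1+\m_E$. So there is a unique $\Q_p$-linear bijection $L_\beta\colon E'\to E$ with $L_\beta(\log c)=\log\beta^*(c)$ for $c\in 1+\m_{E'}$. These maps are compatible with restricting $\beta$ to open subgroups. In the limit, we obtain a $\Q_p$-linear bijection
\[
L_\beta\colon\ov{E'}\to\ov E,\qquad L_\beta(\beta(g)a)=g\,L_\beta(a)\quad(g\in G_E).
\]
Changing the generators of $\Z_p(1)$ multiplies $L_\beta$ by a scalar. So $\sigma_\beta:=L_\beta/L_\beta(1)$ is independent of these choices.
\end{construction}

We call an additive map between algebraic closures of $\Q_p$ \emph{bounded} if it sends the valuation ring to a bounded set. The next lemma is a form of Mochizuki's criterion \cite[Cor.~3.7]{Mo12}.

\begin{lemma}\label{lem:bounded}
If $L_\beta$ and $L_\beta^{-1}$ are bounded, then $\sigma_\beta$ is an isomorphism of fields over $\Q_p$.
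\end{lemma}

\begin{proof}
The map $L_\beta$ extends to a topological isomorphism $C'\to C$ of the completed algebraic closures. We use the following theorem of Fontaine \cite[Th.~A]{Fo}: a continuous $\Q_p$-linear endomorphism of $C$ that commutes with $G_{E_1}$, for a finite extension $E_1/E$, is multiplication by an element of $E_1$.

For $a\in\ov{E'}$, it follows that $L_\beta\circ a\circ L_\beta^{-1}$ is multiplication by some $\sigma(a)\in\ov E$. The map $\sigma$ is a homomorphism of $\Q_p$-algebras, and $L_\beta(a)=\sigma(a)L_\beta(1)$. Thus $\sigma=\sigma_\beta$, which is bijective.
\end{proof}

\subsection{Families over a polydisc}

In this subsection, we fix a $p$-adic field $E$ and put $D=\Sp E\langle T\rangle$, where $T=(T_1,\dots,T_d)$. We denote by $\Delta$ the kernel of $\pi_1(D)\to G_E$. A point $y\in D(E_1)$ over a finite extension $E_1/E$ gives a section $s_y\colon G_{E_1}\to\pi_1(D)$, well defined up to conjugation by $\Delta$. Our aim is Theorem~\ref{thm:rigidity}.

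The ring $E\langle T\rangle$ is factorial. The group $1+\m_E\langle T\rangle$ is $p$-adically complete, since it contains $1+p^2\O_E\langle T\rangle\simeq\O_E\langle T\rangle$ with quotient killed by a power of $p$. So Kummer theory gives
\begin{equation}\label{eq:kummer}
H^1\big(\pi_1(D),\Z_p(1)\big)=\wh{E^\times}\times\{g\in1+\m_E\langle T\rangle : g(0)=1\}.
\end{equation}
The pullback of the class $(\lambda,g)$ along $s_y$ is $\lambda\cdot g(y)$.

\begin{lemma}\label{lem:ball}
Let $h\in E\langle T\rangle$ be non-constant. Then there are $a\in E$ and $m\geq0$ such that $h(D(E))\supset a+p^m\O_E$ and $h(D(\ov E))\supset a+p^m\O_{\ov E}$.
\end{lemma}

\begin{proof}
Some partial derivative $\partial h/\partial T_j$ is non-zero at some point $y\in D(E)$. By the inverse function theorem, $h$ maps a small disc through $y$ in the $T_j$-direction isomorphically, over $E$, onto a disc around $h(y)$.
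\end{proof}

\begin{lemma}\label{lem:split}
Let $\psi\colon\pi_1(D)\to\Z_p^\times$ be a character such that $\psi\circ s_y$ is trivial for every point $y$ over every finite extension of $E$. Then $\psi$ is trivial.
\end{lemma}

\begin{proof}
Suppose not. Then we get a character of $\pi_1(D)$ of some prime order $\ell$ that is trivial on all the sections $s_y$. It is trivial on $s_0(G_E)$, hence non-trivial on $\Delta$. So we may enlarge $E$ and assume that it contains the $\ell$-th roots of unity. By Kummer theory, there is $g\in1+\m_E\langle T\rangle$ that is not an $\ell$-th power, although $g(y)\in E_1^{\times\ell}$ for all $E_1$ and all $y\in D(E_1)$. Hensel's lemma forces $\ell=p$.

Let $\varpi$ be a uniformizer of $E$, let $e$ be the ramification index of $E/\Q_p$, and put $i_0=pe/(p-1)$. This is an integer divisible by $p$, and all elements of $1+\varpi^{i_0+1}\O_E\langle T\rangle$ are $p$-th powers. After multiplying $g$ by a $p$-th power, we may write $g=1+\varpi^ih$ with $i\leq i_0$ as large as possible. The reduction $\ov h$ is then a non-zero polynomial.

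Below, $a$ denotes a point of $D$ over an unramified extension of $E$. In such an extension, an element $1+\varpi^j\cdot(\text{unit})$ with $0<j<i_0$ and $p\nmid j$ is not a $p$-th power.

\emph{Case 1: $p\nmid i$.} Choose $a$ with $\ov h(\ov a)\neq0$. Then $g(a)$ is not a $p$-th power.

\emph{Case 2: $p\mid i$ and $i<i_0$.} We have $(1+\varpi^{i/p}h_1)^p\equiv1+\varpi^ih_1^p\bmod\varpi^{i+1}$ for $h_1\in\O_E\langle T\rangle$. By maximality of $i$, the polynomial $\ov h$ is not a $p$-th power. So $(\partial\ov h/\partial T_j)(\ov a)\neq0$ for some $j$ and $a$. Let $a'$ be obtained from $a$ by adding $\varpi$ to the $j$-th coordinate. Then $g(a')/g(a)=1+\varpi^{i+1}\cdot(\text{unit})$ is not a $p$-th power.

\emph{Case 3: $i=i_0$.} After division by $(\zeta_p-1)^p$, the equation $(1+(\zeta_p-1)z)^p=g$ defines a finite \'etale $\O_E\langle T\rangle$-algebra. Its reduction is an Artin--Schreier cover of affine space over a finite field, and this cover is non-trivial by Hensel's lemma. By the Chebotarev density theorem, some closed point does not split in it. If $a$ lifts this point, then $g(a)$ is not a $p$-th power.

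Each case contradicts the choice of $g$.
\end{proof}

\begin{thm}[Rigidity]\label{thm:rigidity}
Let $k'$ be a $p$-adic field and $q\colon\pi_1(D)\to G_{k'}$ a homomorphism. Suppose that $q\circ s_y$ is injective with open image for every point $y$ over every finite extension of $E$. Then $q(\Delta)=1$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:cft}, the characters $\chi\circ q$ and $\chi$ agree on every section $s_y$. So they are equal by Lemma~\ref{lem:split}. Let $M\subset\ov{k'}$ be the fixed field of $q(\Delta)$. It contains all $p$-power roots of unity.

\emph{Step 1. The group $M^\times$ is $p$-divisible.} Take $c\in M^\times$. The subgroup $q^{-1}(G_{k'(c)})$ is open and contains $\Delta$. After enlarging $E$, we may therefore assume that the image of $q$ fixes $c$. Using (\ref{eq:kummer}), we write
\[
q^*[c]=(\lambda_c,g_c),\qquad q^*[p]=(\lambda_p,g_p).
\]
For $y\in D(E)$, let $u_y$ be the unit that Lemma~\ref{lem:cft} attaches to $q\circ s_y$, viewed as an isomorphism onto its image. Then
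\[
u_y=v\big(\lambda_p\, g_p(y)\big)=v(\lambda_p),\qquad \tau(\lambda_c)+\tau\big(g_c(y)\big)=u_y\,\tau(c).
\]
Hence $\tau(g_c(y))$ does not depend on $y$. In other words, $\mathrm{Tr}_{E/\Q_p}$ is constant on the set of values of $\log g_c$ on $D(E)$. By Lemma~\ref{lem:ball}, $\log g_c$ is constant, and so $g_c=1$. Therefore $q^*[c]$ vanishes on $\Delta$. This means that $q(\Delta)$ fixes all $p$-power roots of $c$.

\emph{Step 2. End of the proof.} Step 1 shows that $q(\Delta)=G_M$ has no quotient of order $p$. For a prime $\ell\neq p$, every unit of a Tate algebra is a constant times an $\ell$-th power, so $\Hom(\Delta,\Z/\ell)=0$. Thus $q(\Delta)$ has no quotient of prime order. Since $G_{k'}$ is prosolvable, $q(\Delta)$ is trivial.
\end{proof}

\section{Local subgroups}

In this section, we fix a normal special domain $R$ of dimension at least $2$, with fraction field $K$. We explain how the points of $R$ appear in the group $G_K$.

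\subsection{The geometry of a special domain}\label{sec:geometry}

Special domains are excellent (see \cite{Va}). So the integral closure of $R$ in a finite extension of $K$ is finite over $R$, and it is again a normal special domain. The ring $R[1/p]$ is Jacobson, and it is not a field because $\dim R\geq2$. In particular, $R$ contains elements that are transcendental over $\Q_p$.

The rigid generic fiber $X_0$ of the formal spectrum of $R$ is an increasing union of affinoids $\Sp B_n$. We need two results of de Jong:
\begin{enumerate}
\item The points of $X_0$ correspond to the maximal ideals of $R[1/p]$, and the completed local rings agree \cite[Lemma~7.1.9]{dJ}. In particular, each $B_n$ is flat over $R[1/p]$.
\item The ring $R$ consists of the functions $f\in\O(X_0)$ with $|f|\leq1$ everywhere \cite[Th.~7.4.1]{dJ}.
\end{enumerate}
Let $k\subset R[1/p]$ be the algebraic closure of $\Q_p$ in $K$. By (1), it is a $p$-adic field. We write $\pr\colon G_K\to G_k$ for the restriction map.

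By \cite[Th.~1.1]{Te}, there is a projective birational morphism $V\to\Spec R[1/p]$ with $V$ regular and integral. We regard $\pi_1(V)$ as a quotient of $G_K$. Let $X$ be the union of the analytifications of the projective $B_n$-schemes $V_{B_n}$. Its points are the closed points of $V$, with the same completed local rings. So $X$ is smooth over $k$.

Since $R$ is normal, $\Gamma(V,\O)=R[1/p]$. Flat base change and GAGA then give $\O(X)=\O(X_0)$, whence
\begin{equation}\label{eq:dJ}
R=\{f\in\O(X) : |f(x)|\leq1\text{ for all }x\in X\}.
\end{equation}
In particular, $X$ is connected.

\begin{defn}
A \emph{chart} is an open immersion $D\to X_E$, where $D$ is a closed unit polydisc over a finite extension $E\subset\ov k$ of $k$, together with a choice of the induced homomorphism $\iota\colon\pi_1(D)\to\pi_1(V)$ over $G_k$.
\end{defn}

Every point of $V(E)=X(E)$ is the origin of a chart over $E$. For any chart, the map $R\to\O(D)$ is injective.

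\subsection{Local subgroups and points}

\begin{defn}
A closed subgroup $H\subset G_K$ is \emph{local} if it is isomorphic to the absolute Galois group of a $p$-adic field.
\end{defn}

This notion depends only on the profinite group $G_K$. We use it through the following theorem.

\begin{thm}[Efrat, Koenigsmann, Pop; {\cite{Ef}, \cite[Th.~4.1]{Ko95}}]\label{thm:EKP}
Let $F$ be a field whose absolute Galois group is isomorphic to that of a $p$-adic field. Then $F$ is $p$-adically closed. That is, $F$ has a henselian valuation $w$ with finite residue field and with the following properties. The value group $\Gamma$ has a least positive element $1$, the quotient $\Gamma/\Z$ is divisible, and $w(p)$ is a positive integer.
\end{thm}

\begin{lemma}\label{lem:center}
Let $H\subset G_K$ be local, and put $k_H=\ov K^H\cap\ov k$. Then $k_H$ is finite over $k$, and $\pr$ maps $H$ isomorphically onto $G_{k_H}$. There is a canonical place of $\ov K^H$ with residue field $k_H$, and it has a center $x_H\in V(k_H)$. The homomorphism $G_{k_H}\simeq H\to\pi_1(V)$ is a section attached to $x_H$.
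\end{lemma}

\begin{proof}
Put $F=\ov K^H$ and let $w$ be as in Theorem~\ref{thm:EKP}. Choose a prime $\ell\neq p$ with $\ell>w(p)$. We claim that
\[
\O_w=\{a\in F : 1+pa^\ell\text{ is an $\ell$-th power in }F\}.
\]
One inclusion is Hensel's lemma. For the other, if $w(a)<0$, then $w(1+pa^\ell)=w(p)+\ell w(a)$ is not divisible by $\ell$. The claim shows that $\O_w$ is canonical. It also shows that $R\subset\O_w$, because $R$ is $p$-adically complete.

The ring $W=\O_w[1/p]$ is a henselian valuation ring with divisible value group, and it contains $k$. Its residue field $F_0$ is a discretely valued extension of $\Q_p$ with finite residue field. So the completion of $F_0$ is finite over $\Q_p$, and hence so is $F_0$. By Hensel's lemma, $F_0$ lifts to a subfield of $W$ containing $k$, which must be $k_H$. As the residue characteristic is $0$ and the value group is divisible, we get
\[
H=G_F\simeq\pi_1(\Spec W)\simeq G_{k_H}.
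\]
Finally, properness of $V$ over $R[1/p]$ gives a morphism $\Spec W\to V$. We define $x_H$ as its restriction to the closed point.
\end{proof}

From now on, we identify $H$ with $G_{k_H}$. For $b\in R$, the series $\exp(p^2b)$ converges to a unit of $R$. Lemma~\ref{lem:center} gives
\begin{equation}\label{eq:evaluation}
[\exp(p^2b)]\big|_H=\exp\big(p^2\,b(x_H)\big)\in\wh{k_H^\times}.
\end{equation}
The value $b(x_H)\in\O_{k_H}$ is the image of $b$ under the canonical place, so it does not depend on $V$.

Conversely, every point comes from a local subgroup:

\begin{construction}\label{con:tangential}
Let $x\in V(E)$ for a finite extension $E\subset\ov k$ of $k$. Choose regular parameters $t_1,\dots,t_d$ at $x$. They define an embedding of $K$ into $F=E((t_d))\cdots((t_1))$, and hence a homomorphism $G_F\to G_K$ over $G_k$. The kernel $J$ of $G_F\to G_E$ is isomorphic to $\wh\Z^{\,d}$. A choice of compatible roots of $t_1,\dots,t_d$ splits $G_F\to G_E$.

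The image of any splitting in $G_K$ is a local subgroup $H$ with $k_H=E$. The map $H\to\pi_1(V)$ is a section attached to $x$, since $G_F\to\pi_1(V)$ factors through $\pi_1(\Spec E[[t_1,\dots,t_d]])=G_E$. By conjugating, we see that every section attached to $x$ lifts to a local subgroup. For any such lift $H$, formula (\ref{eq:evaluation}) shows that $b(x_H)=b(x)$ for all $b\in R$. In particular, an element $b\in R$ is determined by its values $b(x_H)$.
\end{construction}

We end this section with the lemma that gives uniqueness in Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:unique}
Let $F$ be a field of characteristic $0$ that is not algebraic over $\Q$. Let $j_1,j_2\colon\ov F\to\ov K$ be embeddings that send $F$ into $K$ and induce the same homomorphism $G_K\to G_F$. Then $j_1=j_2$.
\end{lemma}

\begin{proof}
We first note that any $f\in\bigcap_nK^{\times p^n}$ is a root of unity. Indeed, $f$ and its roots in $K$ have trivial divisor on $\Spec R$, so they are units of $R$. On the $E$-points of a chart, $f$ therefore takes values in the finite group $\bigcap_nE^{\times p^n}$. By Lemma~\ref{lem:ball}, $f$ is constant on the chart, so it is a root of unity. The same holds in finite extensions of $K$.

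The maps induced by $j_1$ and $j_2$ on $\Z_p(1)$ differ by some $\varepsilon\in\Z_p^\times$. So, for every $f\in\ov F^\times$, we have $[j_1f]=\varepsilon[j_2f]$ over a finite extension of $K$. Taking $f=p$ and restricting to a local subgroup, we get $\varepsilon=1$. Hence $j_1f/j_2f$ is a root of unity for every $f\in\ov F^\times$.

Let $f$ be transcendental over $\Q$. Write $j_1f=\zeta\, j_2f$ and $j_1(f+1)=\zeta' j_2(f+1)$ with roots of unity $\zeta,\zeta'$. Then $(\zeta-\zeta')j_2f=\zeta'-1$, which forces $\zeta=\zeta'=1$. The transcendental elements generate $\ov F$, so $j_1=j_2$.
\end{proof}

\section{The analytic Neukirch--Uchida theorem}

In this section, we prove Theorem~\ref{thm:main}. We fix $R$, $R'$ and $\alpha$ as in that theorem. We keep the notation of the previous section, and we mark the objects attached to $R'$ with a prime. We put $q=\pr'\circ\,\alpha\colon G_K\to G_{k'}$.

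If $H\subset G_K$ is local, then so is $H':=\alpha(H)$. By Lemma~\ref{lem:center}, $\alpha$ induces an isomorphism
\[
\beta_H\colon G_{k_H}\to G_{k'_{H'}}.
\]
We write $L_H$ and $\sigma_H$ for the maps $L_{\beta_H},\sigma_{\beta_H}\colon\ov{k'}\to\ov k$.

For $b\in R'$, we put
\[
\xi_b=\alpha^*[\exp(p^2b)]\in H^1\big(G_K,\Z_p(\chi\circ q)\big),
\]
and we let $\rho_b$ be the corresponding extension of $\Z_p$ by $\Z_p(\chi\circ q)$. We do not yet know that $\chi\circ q=\chi$ on $G_K$. This equality does hold on each local subgroup $H$, and (\ref{eq:evaluation}) gives
\begin{equation}\label{eq:xi}
\xi_b\big|_H=\beta_H^*\Big(\exp\big(p^2\,b(x_{H'})\big)\Big)\in1+\m_{k_H}.
\end{equation}

\subsection{Local construction}

We first attach to each $b\in R'$ an analytic function on every chart of $X$.

\begin{lemma}\label{lem:unramified}
The homomorphism $q$ and the representations $\rho_b$ factor through $\pi_1(V)$.
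\end{lemma}

\begin{proof}
By Zariski--Nagata purity, it is enough to show that they are unramified along each prime divisor $Z\subset V$. We apply Construction~\ref{con:tangential} to a closed point in the regular locus of $Z$, choosing for $t_1$ a local equation of $Z$. The image of $J$ in $G_K$ then contains an inertia group of $Z$. So it suffices to show that $q$ and $\rho_b$ are trivial on $J$.

The group $q(G_F)$ is open in $G_{k'}$, since it contains the image of a local subgroup. Its normal subgroup $q(J)$ is abelian and topologically finitely generated. A topologically finitely generated closed normal subgroup of the absolute Galois group of a $p$-adic field is trivial or open \cite[Th.~1.7(ii)]{Mo12}. Open subgroups are not abelian, so $q(J)=1$.

It follows that $\chi\circ q=\chi$ on $G_F$. So the pullback of $\xi_b$ to $G_F$ is an element
\[
\lambda\, t_1^{a_1}\cdots t_d^{a_d}\in\wh{F^\times},\qquad\lambda\in\wh{E^\times},\quad a_i\in\Z_p.
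\]
We restrict it to two splittings of $G_F\to G_E$. The first is given by roots of $t_1,\dots,t_d$, and the second by the same list with $t_i$ replaced by $t_i/p$. The restrictions are $\lambda$ and $\lambda p^{a_i}$. Both lie in the kernel of $v$ by (\ref{eq:xi}), so $a_i=0$. As $i$ is arbitrary, $\rho_b$ is trivial on $J$.
\end{proof}

Let $D$ be a chart over $E$. We say that a local subgroup $H$ \emph{lies over} $y\in D(k_H)$ if $E\subset k_H$ and the map $H\to\pi_1(V)$ equals $\iota\circ s_y$ for some choice of $s_y$. By Construction~\ref{con:tangential}, every section $\iota\circ s_y$ lifts to a local subgroup. By Lemma~\ref{lem:center}, every local subgroup lies over the origin of some chart.

\begin{prop}\label{prop:chart}
Let $D$ be a chart over $E$.
\begin{enumerate}
\item The map $q\circ\iota$ factors through an injection $\beta_D\colon G_E\to G_{k'}$ with open image. We put $L_D=L_{\beta_D}$.
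\item For $b\in R'$, the class $\iota^*\xi_b$ is the Kummer class of a unique $g_b\in1+\m_E\langle T\rangle$. We put $h_b=\log g_b\in\O(D)$.
\item If a local subgroup $H$ lies over a point $y$ of $D$, then $L_H=L_D$ and
\[
h_b(y)=p^2L_D\big(b(x_{H'})\big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
The map $q$ is injective with open image on local subgroups, and each $\iota\circ s_y$ lifts to one. So (1) follows from Theorem~\ref{thm:rigidity}. By (1) and Lemma~\ref{lem:cft}, the class $\iota^*\xi_b$ has coefficients in $\Z_p(1)$. Its value at the origin lies in $1+\m_E$ by (\ref{eq:xi}), so (2) follows from (\ref{eq:kummer}). In the situation of (3), $\beta_H$ is the restriction of $\beta_D$ to $G_{k_H}$. We conclude by taking logarithms in (\ref{eq:xi}).
\end{proof}

\subsection{Globalization}

The charts need not form an admissible cover of $X$, so we cannot simply glue the functions $h_b$. We show instead that their differentials come from global twisted forms.

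\begin{lemma}\label{lem:forms}
There are a line bundle $\mathcal M$ on $X$ and sections $\omega_b\in\Gamma(X,\mathcal M\otimes\Omega^1_X)$, for $b\in R'$, with the following property. On every chart $D$, there is a basis $\mu$ of $\mathcal M|_D$ such that $\omega_b|_D=\mu\otimes dh_b$ for all $b$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:unramified}, the representation $\rho_b$ defines an extension of $\Q_p$-local systems on $X$,
\[
0\to\mathbb M\to\mathbb L_b\to\Q_p\to0,
\]
where $\mathbb M=\Q_p(\chi\circ q)$ does not depend on $b$. On a chart, it is the Kummer extension of $\Q_p$ by $\Q_p(1)$ attached to $g_b$. In particular, the stalks of $\mathbb M$ and $\mathbb L_b$ are de Rham representations.

We now apply \cite[Th.~3.9]{LZ}. It says that a local system $\mathbb L$ on a connected smooth rigid-analytic space over $k$ is de Rham as soon as one of its stalks is. In that case, $D_{\mathrm{dR}}(\mathbb L)=\nu_*(\wh{\mathbb L}\otimes\O\mathbb B_{\mathrm{dR}})$ is a vector bundle of the same rank, with a connection $\nabla$ and a filtration by subbundles. Here $\nu$ is the projection from the pro-\'etale site. We obtain a complex of filtered vector bundles with connection
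\[
0\to\mathcal M\to\mathcal E_b\to\O_X\to0,\qquad\mathcal M=D_{\mathrm{dR}}(\mathbb M),\quad\mathcal E_b=D_{\mathrm{dR}}(\mathbb L_b).
\]

We compute this complex on a chart. Pro-\'etale locally, choose a generator $\epsilon$ of $\Z_p(1)$, with period $t=\log[\epsilon]$. Choose also a compatible system $g_b^\flat$ of $p$-power roots of $g_b$, and let $\tilde e\in\mathbb L_b$ be the corresponding lift of $1$. (In this paragraph, brackets denote Teichm\"uller lifts.) The sections
\[
\mu=\epsilon\otimes t^{-1},\qquad e=\tilde e\otimes1-\log\big([g_b^\flat]/g_b\big)\cdot\mu
\]
do not depend on these choices. They form a basis of $\mathcal E_b|_D$, in which $\mu$ spans $\mathcal M$ and $e$ spans $\mathrm{Fil}^0$. Teichm\"uller lifts are horizontal, so $\nabla e=\mu\otimes d\log g_b$.

The charts contain all points of $X$. Hence the complex is exact, and $\mathrm{Fil}^0\mathcal E_b\to\O_X$ is an isomorphism. Let $e_b\in\Gamma(X,\mathrm{Fil}^0\mathcal E_b)$ be the preimage of $1$. Then $\omega_b=\nabla e_b$ has the required property.
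\end{proof}

\begin{lemma}\label{lem:nonconstant}
If $b\in R'$ is transcendental over $\Q_p$, then $h_b$ is non-constant on every chart.
\end{lemma}

\begin{proof}
Suppose that $h_b$ is constant on one chart. Since $X$ is smooth and connected, the identity theorem gives $\omega_b=0$. So $h_b$ is constant on every chart.

There are countably many finite extensions $E/k$, and each $X(E)$ is a countable union of compact sets. So we can choose countably many charts such that each point of each $X(E)$ lies in one of them that is defined over $E$. By Lemma~\ref{lem:center}, every local subgroup $H\subset G_K$ has a conjugate lying over a point of one of these charts. Conjugating $H$ replaces $b(x_{H'})$ by a Galois conjugate. So Proposition~\ref{prop:chart}(3) shows that the values $b(x_{H'})$ form a countable set.

On the other hand, $H'$ runs through all local subgroups of $G_{K'}$. By Construction~\ref{con:tangential}, the values $b(x_{H'})$ include all values of $b$ on $X'$. Since $b$ is transcendental, it is non-constant on any chart of $X'$. It therefore takes uncountably many values by Lemma~\ref{lem:ball}, a contradiction.
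\end{proof}

\begin{cor}\label{cor:geometric}
For every local subgroup $H\subset G_K$, the map $\sigma_H\colon\ov{k'}\to\ov k$ is an isomorphism of fields over $\Q_p$.
\end{cor}

\begin{proof}
Choose a chart $D$ such that $H$ lies over its origin, and choose a transcendental $b\in R'$. By Proposition~\ref{prop:chart}(3), all values of $h_b$ on $D(\ov k)$ lie in the additive group $L_H(\O_{\ov{k'}})$. By Lemmas~\ref{lem:nonconstant} and~\ref{lem:ball}, these values contain a coset of $p^m\O_{\ov k}$ for some $m$. Hence
\[
p^m\O_{\ov k}\subset L_H(\O_{\ov{k'}}),
\]
which says that $L_H^{-1}$ is bounded. The same argument for $\alpha^{-1}$ and $H'$ shows that $L_H$ is bounded. Now Lemma~\ref{lem:bounded} applies.
\end{proof}

\begin{thm}\label{thm:ring}
There is a unique map $\theta\colon R'\to R$ such that
\begin{equation}\label{eq:theta}
\theta(b)(x_H)=\sigma_H\big(b(x_{H'})\big)
\end{equation}
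for all $b\in R'$ and all local subgroups $H\subset G_K$. It is a ring isomorphism.
\end{thm}

\begin{proof}
Uniqueness follows from the last assertion of Construction~\ref{con:tangential}.

\emph{Step 1. Construction on a chart.} For a chart $D$, we put
\[
\theta_D(b)=\frac{h_b}{p^2L_D(1)}\in\O(D).
\]
If $H$ lies over a point $y$ of $D$, then $\theta_D(b)(y)=\sigma_H(b(x_{H'}))$ by Proposition~\ref{prop:chart}(3). So Corollary~\ref{cor:geometric} shows that $\theta_D\colon R'\to\O(D)$ is a ring homomorphism and that $|\theta_D(b)|\leq1$ everywhere.

\emph{Step 2. The functions $\theta_D(b)$ come from an element of $R$.} Assume first that $b$ is transcendental over $\Q_p$. By Lemma~\ref{lem:nonconstant}, the section $\omega_b$ has non-zero germ at every point. So it defines an injection $\O_X\to\mathcal M\otimes\Omega^1_X$. Since $\theta_D(b^2)=\theta_D(b)^2$, on each chart we have
\[
\omega_{b^2}|_D=2\,\theta_D(b)\cdot\omega_b|_D.
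\]
Thus the image of $\omega_{b^2}$ in the coherent sheaf $(\mathcal M\otimes\Omega^1_X)/\O_X\omega_b$ has zero germ at every point, and so it is zero. It follows that $\omega_{b^2}=2\,\theta(b)\,\omega_b$ for a unique $\theta(b)\in\O(X)$. This function restricts to $\theta_D(b)$ on each chart.

Any element of $R'$ is a difference of two transcendental elements. So, for every $b\in R'$, there is $\theta(b)\in\O(X)$ that restricts to $\theta_D(b)$ on each chart. By Step 1 and (\ref{eq:dJ}), it lies in $R$. The resulting map $\theta$ is a ring homomorphism and satisfies (\ref{eq:theta}).

\emph{Step 3. The map $\theta$ is bijective.} The same construction for $\alpha^{-1}$ gives $\theta'\colon R\to R'$, which satisfies (\ref{eq:theta}) with $\sigma_H^{-1}$ in place of $\sigma_H$. So $\theta\theta'$ and $\theta'\theta$ preserve the values at all local subgroups. Hence both are the identity.
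\end{proof}

\subsection{End of the argument}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For an open subgroup $U\subset G_K$, let $R_U$ be the integral closure of $R$ in $\ov K^U$. We define $R'_{\alpha(U)}$ in the same way. Theorem~\ref{thm:ring}, applied to $\alpha|_U$, gives an isomorphism $\theta_U\colon R'_{\alpha(U)}\to R_U$.

For a local subgroup $H$, neither $\sigma_H$ nor the canonical place of $\ov K^H$ depends on the open subgroup $U\supset H$. So (\ref{eq:theta}) shows that $\theta_{U_1}$ extends $\theta_U$ whenever $U_1\subset U$. Taking the union and passing to fraction fields, we get an isomorphism $\theta\colon\ov{K'}\to\ov K$ with $\theta(R')=R$.

Let $g\in G_K$. By transport of structure, we have
\[
(ga)(x_{gHg^{-1}})=g\big(a(x_H)\big),\qquad\sigma_{gHg^{-1}}=g\circ\sigma_H\circ\alpha(g)^{-1}
\]
for $H\subset U$ and $a\in R_U$, and the analogue of the first formula holds for $R'$. For normal $U$, it follows that $g\circ\theta_U\circ\alpha(g)^{-1}$ also satisfies (\ref{eq:theta}). So it equals $\theta_U$. This proves that $\alpha(g)=\theta^{-1}g\,\theta$.

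Any isomorphism with this property sends $K'$ onto $K$. So uniqueness follows from Lemma~\ref{lem:unique}.
\end{proof}

\appendix

\section{Counterexamples}

This appendix shows that Theorem~\ref{thm:main} fails for two rings that are close to $\Z_p[[T]]$. Both are excellent by \cite{Va}, and both are regular of dimension $2$ with finite residue fields at all maximal ideals. We write $\FEt(A)$ for the category of finite \'etale $A$-algebras.

\subsection{Henselian local rings}

We compare $f$-adic completions and then apply Elkik's theorem, as Gabber and Zavyalov do for Weierstrass polynomials in \cite[\S2]{GZ}.

\begin{prop}\label{prop:henselian}
Let $\O$ be the henselization of $\Z_{(p)}$. Put $A=\O[[T]]$ and $B=\Z_p[[T]]$, with fraction fields $K$ and $L$. Then $G_L\to G_K$ is an isomorphism, but the fields $K$ and $L$ are not isomorphic.
\end{prop}

\begin{proof}
The ring $A$ is a henselian noetherian local ring with completion $B$. Let $f\in A$ be a non-unit with $f(0)\neq0$. Each $A/f^n$ is $T$-adically complete, and $A/(f^n,T)$ is artinian. So $A/f^n=B/f^n$, and $B$ is the $f$-adic completion of $A$. By Elkik's theorem (see \cite[Th.~5]{El} and \cite[Prop.~5.4.53]{GR}), the functor $\FEt(A[1/f])\to\FEt(B[1/f])$ is an equivalence.

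Every $g\in B$ with $g(0)\neq0$ is a unit multiple of an element of $\Z[[T]]$. Indeed, $\Z$ surjects onto $\Z_p/g(0)$. So we can choose the coefficients of a unit $u\in B$ one at a time in such a way that $ug$ has integer coefficients. Passing to the limit over $f$, we get $\FEt(A_{(T)})\simeq\FEt(B_{(T)})$.

The same holds with $T$ replaced by $T^{1/n}$. Put $K_\infty=\bigcup_nK(T^{1/n})$ and $L_\infty=\bigcup_nL(T^{1/n})$. By Abhyankar's lemma, any finite extension becomes unramified along $T=0$ after adjoining a root of $T$. Hence $\FEt(K_\infty)\simeq\FEt(L_\infty)$. Since $K_\infty\otimes_KL=L_\infty$, we conclude that $\ov K\otimes_KL$ is an algebraic closure of $L$. This proves the first claim.

Suppose that $K$ contained a copy of $\Q_p$. We have $\Q_p^\times=\Q^\times\cdot(1+p\Z_p)$, and $1+p\Z_p$ is $\ell$-divisible for $\ell\neq p$. So the $T$-adic valuation of $K$ would be trivial on this copy. Then $\Q_p$ would embed into the countable field $\Frac\O$, which is absurd.
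\end{proof}

\subsection{Power series over the integers}

Here we use formal patching over $\Z[[T]]$, a method that goes back to Harbater (see \cite{Ha}).

\begin{prop}\label{prop:ZT}
Let $K=\Frac\Z[[T]]$. Then $G_K$ has an automorphism that is not induced by an automorphism of $\ov K$.
\end{prop}

\begin{proof}
Put $A=\Z[[T]]$, $A_1=\Z[1/p][[T]]$, $A_2=\Z_p[[T]]$ and $A_0=\Q_p[[T]]$, and let $K_i=\Frac A_i$.

\emph{Step 1. We have $\FEt(K)\simeq\FEt(K_1)\times_{\FEt(K_0)}\FEt(K_2)$.} Apply formal gluing \cite[Tag~05ES]{Stacks} to the element $p\in A/T^n$ and pass to the limit over $n$. We find that finite projective $A$-algebras are equivalent to pairs of finite projective algebras over $A_1$ and $A_2$ with an isomorphism over $A_0$.

All four rings are regular of dimension at most $2$. So their integral closures in finite \'etale algebras over their fraction fields are finite projective. By excellence, normality of a finite algebra over $A$ or $A_1$ can be tested over the completed local rings $\Z_\ell[[T]]$. Hence a finite $A$-algebra is normal if and only if its base changes to $A_1$ and $A_2$ are. Finally, base change from $A_1$ or $A_2$ to $A_0$ preserves normality. Indeed, $(A_i)_{(T)}\to A_0$ is an extension of discrete valuation rings of residue characteristic $0$ with the same uniformizer. This proves the claim.

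\emph{Step 2. Construction of the automorphism.} Let $\gamma$ be the automorphism $T\mapsto T+T^2$ of $K_2$ and of $K_0$. It extends to $\ov{K_0}$ by $T^{1/n}\mapsto T^{1/n}(1+T)^{1/n}$, and this extension commutes with $G_{K_0}$. So $\gamma^*$ is isomorphic to the identity functor of $\FEt(K_0)$. By Step 1, the rule $(M_1,M_2)\mapsto(M_1,\gamma^*M_2)$ defines an autoequivalence of $\FEt(K)$, and hence an automorphism $\alpha$ of $G_K$.

Let $r_i\colon G_{K_i}\to G_K$ be induced by the inclusion $K\subset K_i$. By construction, $\alpha r_1$ is conjugate to $r_1$, and $\alpha r_2$ is conjugate to the homomorphism induced by $\gamma|_K\colon K\to K_2$.

\emph{Step 3. The automorphism $\alpha$ does not come from $\ov K$.} Suppose that it does, and let $\phi\in\Aut(K)$ be the restriction of the automorphism inducing it. Choose a prime $\ell\neq p$ and let $j\colon K\subset K_1\subset\Frac\Z_\ell[[T]]$ be the inclusion. Then $j\phi$ and $j$ induce conjugate homomorphisms of Galois groups, so suitable extensions of them to $\ov K$ induce the same homomorphism. Lemma~\ref{lem:unique}, for the prime $\ell$, gives $\phi=\mathrm{id}$. The same lemma for the prime $p$ now shows that $\gamma|_K$ is the inclusion $K\subset K_2$. This is false because $\gamma(T)\neq T$.
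\end{proof}

\end{document}
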